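# When Is Full Security Possible Without an Honest Majority?

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines which finite functionalities can be computed with full security, including fairness and guaranteed output delivery, when most parties may be corrupt. We allow any fixed number of parties, any adversary structure, and any randomized functionality with private outputs. Assuming oblivious transfer and broadcast, a fully secure protocol exists if and only if an explicit finite system of linear equations has a solution. The solutions can be read as protocols of bounded length in which probabilities may be negative. It follows that feasibility is decidable in polynomial time, and that the error achievable in $r$ stages is either exponentially small or at least inverse polynomial in $r$. For three parties of whom only one receives output, the system reduces to an orthogonality condition.

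## 1 Introduction

This paper studies which functionalities can be computed with full security when most parties may be corrupt. Full security is the guarantee a trusted third party would give: the corrupt parties learn only their own outputs, and they can neither bias nor withhold the outputs of the others. With broadcast and an honest majority it is always achievable. Without an honest majority it is impossible even for a coin toss (Cleve, 1986). Gordon, Hazay, Katz and Lindell (2011) discovered that some nontrivial functionalities nevertheless remain computable, which raised the problem of saying which ones.

We solve this problem for all finite functionalities. For any number of parties and any family of corruptible coalitions, full security is achievable if and only if a certain finite linear system is solvable. Its unknowns are weights on short lists of backup outputs, and the weights may be negative. Negative weights make the criterion finite, because they let us compress a protocol of any length to a length that depends only on the number of parties. We then show that they cost nothing, because a signed solution can be spread over many rounds until it becomes a probability distribution.

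The criterion gives a decision procedure and a dichotomy for the achievable error. We also solve the system in closed form for three parties of whom only one receives output. This case was open even for Boolean outputs when the receiver has an input.

Earlier characterizations cover special classes. Asharov, Beimel, Makriyannis and Omri (2015) treat a common Boolean output, for two parties or when at most half the parties are corrupt. Alon, Omri and Venkitasubramaniam (2024) treat three parties when a single party, who has no input, receives a single bit. To our knowledge, general feasibility was not known to be decidable. Section 3.1 discusses these papers and the techniques we borrow.

## 2 Model

There is a fixed set $N=\{1,\dots,n\}$ of parties. Party $i$ has an input in a finite set $X_i$ and an output in a finite set $W_i$. A *functionality* is a conditional distribution $f(w\mid x)$ with rational entries, independent of the security parameter $\kappa$. An *adversary structure* $\mathcal C$ is a nonempty family of proper subsets of $N$, closed under taking subsets.

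The parties run in polynomial time and communicate in synchronous rounds over private channels and a broadcast channel. There is no trusted setup. The adversary statically corrupts a coalition $C\in\mathcal C$, leaving $H=N\setminus C$ honest. It is malicious, nonuniform polynomial time, and *rushing*: in each round it receives the honest messages before sending its own. It is *fail-stop* if it deviates only by choosing its random tapes and by making parties fall silent.

In the ideal model a simulator chooses inputs $x'_C$. A trusted party draws $w\sim f(\cdot\mid x'_C,x_H)$, gives $w_C$ to the simulator, and always gives $w_H$ to the honest parties. A protocol is *fully secure* if every adversary has a polynomial-time simulator such that, on all inputs, the joint outputs of the adversary and the honest parties are computationally indistinguishable in the two models.

**Remark 1 (Cryptographic tools).** We use three standard consequences of oblivious transfer and broadcast.

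- Every polynomial-time functionality can be computed with *identifiable abort* against any number of corruptions (Goldreich, Micali and Wigderson, 1987; Cohen and Lindell, 2017). That is, the adversary sees its outputs and then either releases the honest outputs or announces the name of a corrupt party to everyone.
- Such computations compose sequentially, so they may be treated as ideal calls (Canetti, 2000).
- Unforgeable signatures exist (Rompel, 1990).

## 3 Characterization of Full Security

For nonempty $T\subseteq N$, let $f_T(\cdot\mid x_T)$ be the law of $w_T$ when the parties outside $T$ use uniformly random inputs. An output $w_T$ is *valid* if $f_T(w_T\mid x_T)>0$. Restrictions of valid outputs are valid.

Fix a coalition $C$ and its inputs $x_C$. A set $T$ is *visible* if $T\subseteq C$ and *live* if $T\supseteq H$. No set is both.

**What a simulator can do.** Let $A$ be live, and view $f_A$ as a vector in $\mathbb R^{X_H\times W_A}$. A *table* is a real array $c(x'_C,w_C,u)$ with $u\in W_{A\cap C}$. Put
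$$(\Gamma c)(x_H;u,w_H)=\sum_{x'_C,\,w_C}c(x'_C,w_C,u)\,f(w_C,w_H\mid x'_C,x_H).$$
A table is *balanced* if $p(x'_C)=\sum_u c(x'_C,w_C,u)$ does not depend on $w_C$. Its *mass* is then $\sum_{x'_C}p(x'_C)$. A *strategy* is a nonnegative balanced table of mass one. Strategies describe exactly the simulators that choose $x'_C$, receive $w_C$ and report $u$, and $\Gamma c$ is the resulting law of $(u,w_H)$.

The strategies with $\Gamma c=f_A$ form a nonempty convex set. Let $c_A^*$ be a rational one of maximal support, and define
$$\mathcal S_A=\{\Gamma c:\operatorname{supp}c\subseteq\operatorname{supp}c_A^*\},$$
$$\mathcal T_A=\{\Gamma c:\operatorname{supp}c\subseteq\operatorname{supp}c_A^*,\ c\text{ balanced of mass }0\}.$$
These spaces depend on $C$ and $x_{A\cap C}$. We use two facts about them.

- **(F1)** The space $\mathcal S_A$ contains $f_A$ and $\mathcal T_A$, and it is closed under multiplication by functions of $u$. Vectors in $\mathcal T_A$ sum to zero for each $x_H$.
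- **(F2)** If $B\subseteq A$ is live, taking marginals maps $\mathcal S_A$ into $\mathcal S_B$, $\mathcal T_A$ into $\mathcal T_B$, and $f_A$ into $f_B+\mathcal T_B$.

Fact (F1) is immediate. For (F2), the marginal of $c_A^*$, averaged over $x_{A\setminus B}$, is a strategy for $f_B$. Hence each marginal in this average is supported in $\operatorname{supp}c_B^*$.

**What an adversary can do.** A *$T$-script* is defined recursively as $z=(w;s_1,s_2,\dots)$. Here $w\in W_T$, and each *row* $s_t$ has an entry $s_t[T']$, itself a $T'$-script, for every nonempty $T'\subsetneq T$. For a singleton $T$ the rows are empty, so a script is just an output.

The *frozen* script $[w]$ has all rows equal to the *frozen row* $([w_{T'}])_{T'}$. We require that all but finitely many rows of any script equal the frozen row of its output. A script is *short* if, in it and in all scripts nested in it, the rows after
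$$L=2n+2$$
are frozen. We consider only scripts in which every output is valid. For each $T$ and $x_T$, fix one frozen script $*_T$, the *blank*.

Scripts define a game. A *state* consists of an active set $A$ and scripts $(z_T)_{\emptyset\ne T\subseteq A}$. Write $z_A=(w;s_1,s_2,\dots)$ and $s_0=(z_T)_{T\subsetneq A}$. We *run* $z_A$ as follows.

> At step $t=0,1,\dots$ the coalition is shown $v_{t+1}$, the visible entries of $s_{t+1}$. It may then abort one party $j\in A\cap C$. If it does, the game restarts at step $0$ with active set $A\setminus\{j\}$ and scripts $(s_t[T])_{T\subseteq A\setminus\{j\}}$. If it never does, the outcome is $w$.

Only the live entries of a state affect the game, so we discard the others when $C$ is fixed.

A *pattern* $\pi=((t_1,j_1),\dots,(t_k,j_k))$ lists the steps and parties of $k\geq0$ successive aborts. It determines the final active set $A_\pi$, the outcome $o_\pi$, and the coalition's entire view $V_\pi$. For $k\ge1$, let $V^-_\pi$ be the view at the moment of the last abort, and let $\pi^-$ be the pattern without that abort.

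Let $P=(P_{x_H})$ be a family of finite signed measures on states. We write $P[g;o]$ for the vector $(x_H,y)\mapsto\int g\,1\{o=y\}\,dP_{x_H}$. We call $P$ *consistent* if, for all patterns and all bounded functions $g$,
$$P[g(V_\pi);o_\pi]\in\mathcal S_{A_\pi},\tag{S}$$
$$P[g(V^-_\pi);o_\pi]-P[g(V^-_\pi);o_{\pi^-}]\in\mathcal T_{A_\pi}\qquad(k\geq 1).\tag{T}$$
In (T), the outcome $o_{\pi^-}$ is restricted to $A_\pi$. Informally, (S) says that one query to $f$ explains the view. Condition (T) says that an abort moves the outcome only in directions that a simulator can reproduce.

**Definition 1.** A family $\lambda=(\lambda_{x_A})$ of finite signed measures on $A$-scripts is *admissible* if $w$ has marginal $f_A$ and the following holds for every $C\in\mathcal C$ for which $A$ is live, and every $x_C$. Conditions (S) and (T) hold for all patterns that are empty or have $t_1\ge1$, and for all bounded $g$,
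$$\lambda[g(v_1);w]\in\mathbb R f_A+\mathcal T_A.\tag{I}$$

None of these conditions involves $s_0$. Our main result says that they decide feasibility.

**Proposition 3.1.** *Assume oblivious transfer. Then $f$ can be computed with full security against $\mathcal C$ if and only if there is an admissible family supported on short $N$-scripts. The "only if" direction needs no assumption.*

*Proof.* See Appendices A and B. ∎

There are finitely many short scripts, and all conditions on their weights are linear equations. We call them *the linear system of $(f,\mathcal C)$*. The next result records what this system says about complexity.

**Proposition 3.2.** *Fix $n$.*

1. *The linear system can be constructed and solved in time polynomial in the size of the table of $f$.*
2. *Suppose it is solvable, and assume oblivious transfer. For every efficiently computable, polynomially bounded $r=r(\kappa)$, there is a protocol with at most $n(r+1)$ calls to computation with identifiable abort and error $e^{-\Omega(r)}+\operatorname{negl}(\kappa)$.*
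3. *Suppose it is unsolvable. Then every $r$-round protocol has an efficient fail-stop attack, with constant output length, on which every simulator has statistical error $\Omega(r^{-d})$. Here $d$ depends only on $n$.*

*Proof.* Let $K=\max_i|W_i|$. There are at most $K^{O_n(1)}$ short scripts. It suffices to consider patterns with all $t_i\le L+1$, since later rows repeat row $L+1$, and to let $g$ be the indicator of a single view. The support of each $c_A^*$ is found by linear programming, and the rest is Gaussian elimination. Parts 2 and 3 are established in Appendices B and A, respectively. ∎

Thus any $r=\omega(\log\kappa)$ suffices for every feasible functionality. Superlogarithmically many rounds are already necessary for three-party majority (Gordon and Katz, 2009). The two classical cases illustrate how the system works.

**Example 1 (Honest majority).** Suppose no two coalitions in $\mathcal C$ cover $N$. Draw $w\sim f$. In row 1, put $[w_T]$ if $T$ is live for some coalition, and a blank otherwise. Freeze all later rows. Then $v_1$ is blank, every outcome is a restriction of $w$, and the view is a function of $(x_C,w_C)$. So the family is admissible.

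**Example 2 (Coin tossing).** Let two parties receive the same uniform $w\in\{\pm1\}$. All the spaces $\mathcal T_A$ are zero. Write row $t$ as $(a_t,b_t)$, and let $E$ denote integration against an admissible family. Condition (T) gives
$$E[a_{t+1}w]=E[a_{t+1}b_t]=E[wb_t]=E[a_tb_t]=E[a_tw].$$
Condition (I) gives $E[a_1w]=0$, whereas $E[a_{L+1}w]=1$. So the system is unsolvable.

### 3.1 Relationship to Prior Work

**Remark 2 (Existing criteria).** The two-party Boolean characterization of Asharov et al. (2015) builds on Gordon et al. (2011), Asharov, Lindell and Rabin (2013), Asharov (2014) and Makriyannis (2014). Gordon and Katz (2009) and Dachman-Soled (2020) treat particular multiparty functions and adversary structures.

The closest work to ours is Daza and Makriyannis (2017). They compile a constant-round two-party protocol that is passively secure and resists "sampling attacks" into a fully secure one, and they leave the characterization open. Conditions (S) and (T) are linear, multiparty analogues of their two requirements. By admitting signed protocols, we obtain conditions that are also necessary.

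**Remark 3 (Sources of the techniques).** Extracting backup outputs from a protocol goes back to Cleve (1986). The geometrically distributed special round is due to Gordon et al. (2011). Secret-shared backups for subsets of parties appear in Gordon and Katz (2009) and Beimel, Omri and Orlov (2010). Perturbing the simulator around an interior point follows Asharov (2014). The insight that privacy can constrain the output of a *corrupt* party, which underlies our use of $\operatorname{supp}c_A^*$, comes from Halevi et al. (2019) and Alon et al. (2024). We also use expansions of the type introduced by Hoeffding (1948).

The main new steps are the compression in Lemma A.2, the removal of negative weights in Lemma B.1, and the recursive simulator in Lemma B.2.

### 3.2 Three Parties with Solitary Output

Let $n=3$, let any two parties be corruptible, and suppose only party 3 receives an output $w\in W$. Halevi et al. (2019) showed that full security can fail here, even though fairness is not at issue. Alon et al. (2024) settled the case in which $w$ is a bit and party 3 has no input. Alon, Saldman and Omri (2025) allow party 3 an input and analyze a family of special-round protocols for Boolean outputs. We give the answer in general.

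Fix $x_3$ and let $\{i,j\}=\{1,2\}$. Write $\mathcal T^i\subseteq\mathbb R^{X_i\times W}$ for the space $\mathcal T_{\{i,3\}}$ of the coalition $\{j,3\}$. Adapting a term of Daza and Makriyannis (2017), call $u_i\in\mathbb R^{X_i\times W}$ a *lock* if it is orthogonal to $f_{\{i,3\}}$ and to $\mathcal T^i$.

**Proposition 3.3.** *Assume oblivious transfer. Such a functionality can be computed with full security if and only if, for every $x_3$ and all locks $u_1,u_2$,*
$$\sum_{x_1,x_2,w}f(w\mid x_1,x_2,x_3)\,u_1(x_1,w)\,u_2(x_2,w)=0.\tag{1}$$

*Proof.* See Appendix C. ∎

**Example 3 (Correlated noise).** Parties 1 and 2 hold bits, and party 3 receives $w=(x_1\oplus e_1,x_2\oplus e_2)$. Suppose each noise bit equals 1 with probability at most $1/2$, conditional on either value of the other. Let $u_i=1\{w_i\ne x_i\}-\Pr[e_i=1]$.

No strategy of $\{j,3\}$ guesses a uniform $x_i$ better than by reporting $w_i$. So $c^*_{\{i,3\}}$ minimizes $\langle u_i,\Gamma c\rangle$ over strategies, with value zero. It can be perturbed in both directions along any table defining $\mathcal T^i$, so $u_i$ is a lock. The left side of (1) equals $4\operatorname{Cov}(e_1,e_2)$. Hence any correlation between the noise bits rules out full security.

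### 3.3 Extensions

**Weaker notions of security.** The necessity proof uses only fail-stop adversaries and allows unbounded simulators. A finite functionality that is computable in this weaker sense is therefore computable against malicious adversaries. The simulator can moreover be efficient and, given the ideal calls of Remark 1, need not rewind.

**Growing parameters.** The constants in our protocol depend on $f$ and $n$ and may be very large. We make no claim about families whose domains or number of parties grow with $\kappa$, or about networks without broadcast.

## 4 Implications for Protocol Design

A designer who wants full security for a finite task can begin by solving the linear system. If it is unsolvable, no protocol in this model will succeed, so the functionality or the adversary structure must change. If it is solvable, any solution can be compiled into a protocol and its simulator. When looking for a solution by hand, as in Proposition 3.3, the designer may ignore whether the probabilities are nonnegative.

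## References

Alon, B., E. Omri and M. Venkitasubramaniam (2024). Can Alice and Bob guarantee output to Carol? *EUROCRYPT*.

Alon, B., B. Saldman and E. Omri (2025). New techniques for analyzing fully secure protocols: A case study of solitary output secure computation. Cryptology ePrint 2025/522.

Asharov, G. (2014). Towards characterizing complete fairness in secure two-party computation. *TCC*.

Asharov, G., A. Beimel, N. Makriyannis and E. Omri (2015). Complete characterization of fairness in secure two-party computation of Boolean functions. *TCC*.

Asharov, G., Y. Lindell and T. Rabin (2013). A full characterization of functions that imply fair coin tossing and ramifications to fairness. *TCC*.

Beimel, A., E. Omri and I. Orlov (2010). Protocols for multiparty coin toss with dishonest majority. *CRYPTO*.

Canetti, R. (2000). Security and composition of multiparty cryptographic protocols. *Journal of Cryptology* 13.

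Cleve, R. (1986). Limits on the security of coin flips when half the processors are faulty. *STOC*.

Cohen, R. and Y. Lindell (2017). Fairness versus guaranteed output delivery in secure multiparty computation. *Journal of Cryptology* 30.

Dachman-Soled, D. (2020). Revisiting fairness in MPC: Polynomial number of parties and general adversarial structures. *TCC*.

Daza, V. and N. Makriyannis (2017). Designing fully secure protocols for secure two-party computation of constant-domain functions. *TCC*.

Goldreich, O., S. Micali and A. Wigderson (1987). How to play any mental game. *STOC*.

Gordon, S. D., C. Hazay, J. Katz and Y. Lindell (2011). Complete fairness in secure two-party computation. *Journal of the ACM* 58.

Gordon, S. D. and J. Katz (2009). Complete fairness in multi-party computation without an honest majority. *TCC*.

Halevi, S., Y. Ishai, E. Kushilevitz, N. Makriyannis and T. Rabin (2019). On fully secure MPC with solitary output. *TCC*.

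Hoeffding, W. (1948). A class of statistics with asymptotically normal distribution. *Annals of Mathematical Statistics* 19.

Hoffman, A. J. (1952). On approximate solutions of systems of linear inequalities. *Journal of Research of the National Bureau of Standards* 49.

Makriyannis, N. (2014). On the classification of finite Boolean functions up to fairness. *SCN*.

Rompel, J. (1990). One-way functions are necessary and sufficient for secure signatures. *STOC*.

## A Proof of Proposition 3.1: Necessity

*Proof.* Fix $\kappa$ and an $r$-round protocol. The fail-stop adversaries used below have constant output length and a fixed polynomial size. Let $\varepsilon$ be the least number such that each of them has a simulator, of any complexity, with statistical error at most $\varepsilon$ on all inputs. If the protocol is fully secure, then $\varepsilon$ is negligible, because a nonuniform adversary can play the worst of them for each $\kappa$.

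We construct a family on short scripts that violates each equation of the system by $O(r^d\varepsilon)$, with constants depending only on $f$. The violation of an unsolvable finite linear system is bounded away from zero. So this proves both necessity and part 3 of Proposition 3.2.

*Step 1: From the protocol to a script.* Let $\xi$ be the local states of the parties in $T$ after round $k$, including their inputs and random tapes. Continue the protocol with everyone outside $T$ silent. Let $w$ be the outputs, and let $\xi_m$ be the states after round $m\ge k$. Define $Z(T,k,\xi)=(w;s_1,s_2,\dots)$ by
$$s_t[T']=Z(T',m,\xi_m|_{T'}),\qquad m=\min(k+t-1,r).$$
If $w$ is invalid, use the blank instead. By induction, all rows from $q=r+1$ on are frozen, and $Z(T,k,\xi)$ is computable from $\xi$ in polynomial time. Let $P$ be the law of $Z(N,0,\xi)$ under random tapes.

While $Z(A,k,\xi)$ is being run, the abort $(t,j)$ corresponds to $j$ falling silent from round $k+\max(t,1)$. The views $v_1,\dots,v_{t+1}$ depend only on the states that $A\cap C$ would have up to round $k+t$ without this abort. A rushing adversary can compute these before it decides. Thus a fail-stop adversary can play the game.

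Call a vector a *mixture for $A$* if it is the law of $w_A$ when the inputs outside $A$ are drawn from some fixed distribution. A pattern $\pi$ prescribes a fixed schedule of silences. By security against the coalition $N\setminus A_\pi$, the law of the outputs of $A_\pi$ is within $O(\varepsilon)$ of a mixture. In particular, the probability that a script run along $\pi$ was replaced by a blank is $O(\varepsilon)$. We absorb this event into the error terms.

*Step 2: $P$ satisfies the conditions approximately.* Let $g$ be Boolean and computed by a circuit of the allowed size. All approximations in this step are up to $O(\varepsilon)$. Correctness shows that $w$ has law approximately $f$.

For (S), let the adversary follow $\pi$ and output $g(V_\pi)$ together with the outputs of $A_\pi\cap C$. Split its simulator's strategy according to the reported bit, as $c_0+c_1$ with $c_0,c_1\geq0$. Then $\Gamma c_1\approx P[g(V_\pi);o_\pi]$, and $\Gamma(c_0+c_1)$ is close to a mixture. By Lemma A.1(a), $c_0+c_1$ is $O(\varepsilon)$ outside $\operatorname{supp}c^*_{A_\pi}$, and hence so is $c_1$. Lemma A.1(b) gives (S).

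For (T), consider three adversaries that follow $\pi^-$ and report the outputs of $A_\pi\cap C$. They make the last abort of $\pi$ when $g(V_\pi^-)=0$, when $g(V_\pi^-)=1$, and never. Let $c_0,c_1,c'$ be their simulators' strategies. Then $\Gamma c'$ approximates the law of $o_{\pi^-}$ restricted to $A_\pi$. Also, $\Gamma(c_0+c_1)/2$ approximates the average of that law and the law of $o_\pi$. Both are close to mixtures, so all three strategies are $O(\varepsilon)$ outside the support. The left side of (T) is approximately $\Gamma(c_1-c')$, and $c_1-c'$ is balanced of mass zero. Lemma A.1(b) gives (T).

For (I), note that $v_1$ is determined by $x_C$ and the tapes of $C$. For each value of these tapes, take a strategy that simulates the adversary that follows the protocol with them and reports its outputs. Average these strategies with weight $1\{g(v_1)=b\}$ to obtain balanced tables $c_b\ge0$, for $b=0,1$. Then $\Gamma(c_0+c_1)\approx f$ and $\Gamma c_1\approx P[g(v_1);w]$. Lemma A.1 gives (I).

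*Step 3: Compression.* Process the sets $T$ in order of decreasing size. When $T$ is processed, apply the map $K$ of Lemma A.2 to every $T$-script and expand multilinearly. Leave untouched the frozen rows after $L$ of the scripts already processed. Only boundedly many $T$-scripts are affected, so the expansion has $r^{O_n(1)}$ terms.

We claim that each expression in (S), (T) or (I) for the new family is a signed sum of $r^{O_n(1)}$ expressions of the same kind for the old family. These have the same target space and Boolean functions $g\circ h$, where $h$ only copies and blanks entries. There are three cases.

- If $T$ is visible, then $K$ acts only on the view, and the claim is immediate.
- If $T$ is not visible and is never the active set along the pattern, nothing changes, because $K$ has total mass one.
- Otherwise exactly one $T$-script is run, and the pattern determines its position. If this script is untouched, nothing changes. If not, apply part (a), (b) or (c) of Lemma A.2, according as its run is aborted at step $0$, at a step $i\ge1$, or never. In case (b), everything after the abort is determined by the live entries of row $i$. So each term is an old expression with the step $i$ replaced by $t$.

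For $T=N$, condition (I) is unchanged by part (a). After all sets are processed, the family is supported on short scripts and has the same marginal for $w$. By Step 2, it violates each equation by $O(r^d\varepsilon)$. ∎

**Lemma A.1.** *Let $A$ be live.*

*(a) If $c$ is a strategy and $\Gamma c$ is within $\delta$ of a mixture for $A$, then $c=O(\delta)$ outside $\operatorname{supp}c_A^*$.*

*(b) If a table $c$ is $O(\delta)$ outside $\operatorname{supp}c_A^*$, then $\Gamma c$ is within $O(\delta)$ of $\mathcal S_A$. If $c$ is also balanced of mass $a$, then $\Gamma c$ is within $O(\delta)$ of $af_A+\mathcal T_A$.*

*Proof.* We use the bound of Hoffman (1952): the distance from a point to a fixed nonempty polyhedron is at most a constant times the largest violation of its defining constraints.

For (a), the bound places $c$ within $O(\delta)$ of a strategy $\bar c$ for which $\Gamma\bar c$ is exactly a mixture, say with input distribution $\mu$. The uniform distribution equals $\beta\mu+(1-\beta)\mu'$ for some $\beta>0$ and some distribution $\mu'$. Let $c'$ be a strategy for the mixture $\mu'$. Then $\beta\bar c+(1-\beta)c'$ is a strategy for $f_A$, so $\operatorname{supp}\bar c\subseteq\operatorname{supp}c_A^*$.

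For (b), apply the bound to $c$ and to $c-ac_A^*$, using the linear spaces of tables that define $\mathcal S_A$ and $\mathcal T_A$. ∎

**Lemma A.2.** *Consider $T$-scripts $z=(w;s_1,s_2,\dots)$ whose rows are frozen from row $q$ on. There is a formal sum $Kz$ of $O(q^n)$ scripts, with coefficients $\pm1$ adding up to one. Each summand has output $w$, is frozen after row $L$, and is obtained from $z$ by a fixed rule that copies and blanks entries. For every coalition for which $T$ is live:*

*(a) The marginal of $Kz$ on its first row is $s_1$.*

*(b) For $i\ge1$, record from each summand the visible entries of rows $1,\dots,i+1$ and the live entries of row $i$. The result is a sum of $O(q^n)$ terms*
$$\pm\big(h(v_1,\dots,v_{t+1}),\ \text{live entries of }s_t\big),$$
*where the sign, the index $t\geq 1$ and the copying and blanking map $h$ do not depend on $z$.*

*(c) The view of each summand is a fixed function of the view of $z$.*

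*Proof.* For a row $s$ and $U\subseteq T$, let $s^U$ be $s$ with its entries $T'\subseteq U$ blanked. Let $*$ be the blank row. For a set $S$ of entries, put
$$D_Ss=\bigotimes_{T'\in S}\big(s[T']-*_{T'}\big)\otimes\bigotimes_{T'\notin S}*_{T'},\qquad\text{so that}\qquad\sum_SD_Ss=s.$$
Define a formal sum of pairs of indices,
$$J_k=(k,k)+\sum_{t=k}^{q-1}\big[(t,t+1)-(t,t)\big].$$
Its first marginal is $k$, and its second marginal is $q$ by telescoping. Now define formal sums of sequences of rows by
$$R(U,k)=(*,s_q^U,s_q,s_q,\dots)+\sum_{\pm(t,t')\text{ in }J_k}\ \sum_{S}\pm\Big(D_Ss_t^U,\ s_{t'}^U,\ R\big(U\cup\textstyle\bigcup S,\,t'\big)\Big).$$
Here $S$ ranges over nonempty sets of entries, none of which is contained in $U$. Set $Kz=(w;R(\emptyset,1))$.

The set $U$ grows strictly with each recursive call. This gives the bounds on the length and the number of terms, and (c) is clear. Each $D_Ss$ with $S\neq\emptyset$ has mass zero, so $R(U,k)$ has mass one. On the first two rows, the leading term supplies the missing case $S=\emptyset$. Hence the first two rows of $R(U,k)$ have marginal
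$$\sum_{\pm(t,t')\text{ in }J_k}\pm(s_t^U,s_{t'}^U).\tag{2}$$
In particular its first row has marginal $s_k^U$, which proves (a).

For (b), unfold the recursion until row $i$ is one of the first two rows of some $R(U,k)$ or lies in its leading term. The rows preceding this $R(U,k)$ are built from $s_1,\dots,s_k$.

If $U\not\subseteq C$, one of those rows has a factor $s_t[T']-*_{T'}$ with $T'$ not visible. This factor is not recorded and has mass zero, so the contribution vanishes.

If $U\subseteq C$, then blanking the subsets of $U$ changes no live entry, and there are three possibilities.

- If row $i$ is the first row, use (2), in which $k\le t$ and $t'\le t+1$.
- If it is the second row of a term other than the leading one, its live entries are those of $s_{t'}$. The next row has as its marginal a blanked copy of $s_{t'}$. So the term has the required form with index $t'$.
- If it is the second or a later row of the leading term, the term has the required form with index $q$. ∎

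## B Proof of Proposition 3.1: Sufficiency

*Proof.* Let $\lambda$ be admissible and supported on short $N$-scripts. Since the system is rational, we may take $\lambda$ rational. All constants below are also chosen rational.

*Step 1: Solutions for subsets.* Fix a nonempty $A$ and let $D=N\setminus A$. For nonempty $T\subseteq A$, project $(T\cup D)$-scripts to $T$-scripts recursively: keep $w_T$, and let the new entry $s_t[T']$ be the projection of $s_t[T'\cup D]$. Let $\lambda^A$ be the projection of $\lambda$, averaged over uniform $x_D$.

For $C\supseteq D$, a pattern in the projected game is a pattern in the original game that never aborts a member of $D$. Its view is a function of the original view, and its outcome is a restriction of the original outcome. By (F2), $\lambda^A$ is admissible. It is supported on short scripts.

*Step 2: Probability distributions.* A *perfect simulator* for a family of distributions on states plays the game with the adversary and queries the trusted party once. It must reproduce the joint law of the view and $w_H$ exactly, for every adversary and every $x_H$.

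By induction on $|A|$, we construct distributions $\Pi_A=\Pi_A(\cdot\mid x_A)$ on $A$-scripts and constants $\eta_A\in(0,1)$ with the following properties. The last two are required for every $C\in\mathcal C$ for which $A$ is live.

- **(P1)** The output has law $f_A$, and every short script has positive probability.
- **(P2)** The law $\rho_A=\bigotimes_{H\subseteq T\subseteq A}\Pi_T$ on states is consistent.
- **(P3)** Every consistent $P$ with $P[1;w]\in f_A+\mathcal T_A$ and $|P-\rho_A|\le\eta_A\rho_A$ has a perfect simulator.

Inequalities between measures are pointwise. Suppose the construction is complete for the proper subsets of $A$. A *dummy row* has independent entries with laws $\Pi_T$, $T\subsetneq A$. Define a law $Q_\alpha$ on $A$-scripts as follows. Independently draw $w\sim f_A$ and an integer $\tau$ with
$$\Pr[\tau=L+i]=\alpha(1-\alpha)^i,\qquad i\ge0.$$
Let rows $1,\dots,\tau$ be independent dummy rows, and freeze the later rows.

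Take $\delta_0$ from Lemma B.2. Apply Lemma B.1 with $\delta=\delta_0/3$ and a sufficiently small $\alpha\le\delta_0$ to obtain $\Pi_A$. Then (P1) and (P2) hold, and (P3) holds with $\eta_A=\delta_0/3$. In particular, $\rho_A$ itself has a perfect simulator.

*Step 3: The protocol.* The parties make a sequence of calls with identifiable abort. Each call generates a fresh signing key, signs its labelled private outputs, and gives everyone the verification key. Later calls check these signatures. If a party's input is not properly signed, the call outputs only that party's name, which counts as an abort.

First, the parties make a call that returns their inputs signed. They repeat it, removing the named party each time, until it succeeds for some set $A$.

They then play the game from independent scripts $z_T\sim\Pi_T$, $T\subseteq A$. Each $z_T$ is cut to $r$ rows at every level of nesting and is stored in additive shares among the members of $T$. An initial script is sampled, from the signed inputs, and shared only by the call that starts to run it. This does not change the game.

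Step $t=0,\dots,r-1$ is one call among the active parties. It reconstructs $z_A$ internally and outputs fresh sharings of the entries of $s_{t+1}$. If the call succeeds, these replace the stored sharings for $T\subsetneq A$. Otherwise the named party is removed, and the others restart at step $0$ with the stored sharings. After $r$ consecutive successful steps, each active party $i$ outputs $z_{\{i\}}$.

Except with negligible probability, no signature is forged. The coalition's shares are random sharings of the visible entries, together with independent uniform strings. So any adversary induces an adversary in the game that never aborts after step $r-1$ of a run.

The outputs of the protocol and the game differ only if some script that is run has an unfrozen row $r$. There are $r^{O_n(1)}$ candidates. Each $\Pi_T$ is at most twice the corresponding $Q_\alpha$, under which an entry is either dummy or frozen. By induction, each candidate therefore has an unfrozen row $r$ with probability $e^{-\Omega(r)}$.

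We use the perfect simulator for $\rho_A$ and stop it when the protocol ends. If it has not yet made its query, it does so with the strategy $c^*$ of the final active set, as it eventually would in the game. The total error is $e^{-\Omega(r)}+\operatorname{negl}(\kappa)$.

*Step 4: Efficiency.* To sample $\Pi_A$, draw from $Q_\alpha$ and accept with probability half the density given in Lemma B.1.

For the simulator, let the *type* of a script be the script itself if it is short, and "other" if not. There are finitely many types. The densities in Lemma B.1 depend on entries only through their types. Inductively, the same holds for $dP/d\rho_A$ for every family $P$ that arises in Lemma B.2. So $P$ is described by boundedly many rationals.

Moreover, $\Pi_A$ is a geometric mixture of shifts of finitely many product measures. Hence the probabilities of sequences of types that Lemma B.2 needs are sums of $O(r)$ products and geometric tails. They are computable exactly in polynomial time, since the recursion has depth at most $n$. The simulator samples the next types from these probabilities, and samples entries given their types by rejection. Cutting off all loops after $\kappa$ iterations adds negligible error. Taking $r=\kappa$ gives full security. ∎

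**Lemma B.1.** *Assume (P1) and (P2) for the proper subsets of $A$, and let $\delta\in(0,1)$. For all sufficiently small $\alpha>0$, there is a distribution $\Pi_A$ with output law $f_A$ such that $|\Pi_A-Q_\alpha|\le\delta Q_\alpha$ and (P2) holds for $A$.*

*Proof.* Throughout, coalitions are those $C\in\mathcal C$ for which $A$ is live. We write $\delta_a$ for the point mass at $a$.

*Terms.* A *slot* is a position $y=(t,T)$ with $t\ge1$ and $\emptyset\ne T\subsetneq A$. A *term* is specified by:

- a length $\ell\ge L$ and a set $S$ of slots in rows $1,\dots,\ell$;
- a short script $a_y$ for each $y=(t,T)\in S$, which may depend on $w_T$;
- a coefficient $\varphi(x_A,w)$ that vanishes unless $w$ and all the $a_y$ are valid.

The term is the signed measure that gives $w$ weight $\varphi$ and, given $w$, is a product over slots. The factor is $\delta_{a_y}-\Pi_T$ in the slots of $S$ and $\Pi_T$ in the other slots of rows $1,\dots,\ell$. Later rows are frozen. The *level* $U$ of the term is the union of the sets $T$ occurring in $S$. We require that $\varphi\in\mathcal S_A$ for every coalition $C\supseteq U$ and every $x_C$.

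Substitute $\delta_a=\Pi_T+(\delta_a-\Pi_T)$ in every slot of rows $1,\dots,L$. This writes $\lambda^A$ as a finite sum of terms with coefficients
$$\varphi=\lambda^A\big[1\{\text{slot }y\text{ holds }a_y\text{ for all }y\in S\};w\big].$$
They meet the requirement by (S). The term with $S=\emptyset$ has coefficient $f_A$. We now replace the other terms one at a time.

*Replacing a term.* Let $X$ be a term with $S\ne\emptyset$, and put $p=\ell+1$. Call $(t,T)$ a *$U$-slot* if $T\subseteq U$. Given $w$, let $\gamma$ be the factor of $X$ on the $U$-slots of rows $1,\dots,p$. It has mass zero. By (P1), it has a density $\psi$ with respect to the dummy law, with $|\psi|\le G$ for some constant $G\geq1$.

For odd $m$, let $M(y)=\sum_I\hat M_I\prod_{i\in I}y_i$ be the multilinear polynomial that equals the majority function on $\{\pm1\}^m$. Then $\hat M_\emptyset=0$, and $|M|\le1$ on $[-1,1]^m$. With uniform random signs $y_i$,
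$$\sigma_m:=\sum_i\hat M_{\{i\}}=\mathbb E|y_1+\dots+y_m|\longrightarrow\infty.$$
Put $\beta_I=\hat M_I\,G^{1-|I|}/\sigma_m$, so that $\sum_i\beta_{\{i\}}=1$.

For nonempty $I\subseteq\{1,\dots,m\}$ with $k=\max I$, split rows $1,\dots,kp$ into blocks of $p$ rows. Number the blocks backwards, so that block $k$ comes first. Let $Y_I$ give $w$ weight $\varphi$ and, given $w$, be the following product.

- The $U$-slots of block $i$ carry $\gamma$ if $i\in I$, and are dummy otherwise.
- The other slots are dummy in rows $1,\dots,\ell$ and frozen afterwards.
- All slots after row $kp$ are frozen.

Thus $Y_{\{1\}}=X$. We claim that adding $E=\sum_I\beta_IY_I-X$ to a family preserves admissibility.

On $w$ and rows $1,\dots,p$, the marginal of $Y_I$ equals that of $X$ if $|I|=1$, and it vanishes if $|I|\geq2$. So this marginal of $E$ vanishes. Hence $E$ contributes nothing to the output law, to (I), or to any pattern with $1\le t_1\le\ell$.

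Now consider a pattern that is empty or has $t_1>\ell$. If $U\not\subseteq C$, then some slot of $S$ in the first block is neither seen nor run. Its factor has mass zero, so each $Y_I$ contributes zero.

If $U\subseteq C$, then no live slot is a $U$-slot, so the live slots are frozen after row $\ell$. All outcomes are then restrictions of $w$, and the expression in (T) vanishes. The factors in invisible slots have mass one, and those in visible slots depend only on $x_C$ and $w_{A\cap C}$. So the expression in (S) is a marginal of $\varphi$ times a function of $w_{A\cap C}$. It lies in $\mathcal S_{A_\pi}$ by (F1) and (F2). This proves the claim.

Let $Y_I^0$ be defined like $Y_I$, but with the slots that are not $U$-slots dummy through row $kp$. Expand each frozen factor in rows $1,\dots,kp$ as $\Pi_T+(\delta_{[w_T]}-\Pi_T)$. This shows that $Y_I-Y_I^0$ is a finite sum of terms with coefficient $\varphi$ and level strictly containing $U$.

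We may therefore replace $X$ by $Z=\sum_I\beta_IY_I^0$, which we set aside, plus finitely many terms of larger level. Levels cannot grow beyond $A$, so the process ends. The result is an admissible family $\lambda'$, equal to the term with $S=\emptyset$ plus finitely many measures $Z$.

*Positivity.* Define
$$\Pi_A=\sum_{i\ge0}\alpha(1-\alpha)^i\,\big(i\text{ independent dummy rows, followed by }\lambda'\big).$$
In each summand, record $\tau=i+L$ for the term with $S=\emptyset$, and $\tau=i+p\max I$ for $Y_I^0$. The term with $S=\emptyset$ contributes exactly $Q_\alpha$.

Let $\psi_j$ be $\psi$ evaluated on the $j$th block of $p$ rows, counting backwards from row $\tau$. On pairs consisting of $\tau$ and a script, the contribution of $Z$ has density
$$\frac{\varphi}{f_A}\sum_{I:\ p\max I\le\tau}(1-\alpha)^{L-p\max I}\,\beta_I\prod_{j\in I}\psi_j\tag{3}$$
with respect to $Q_\alpha$. At $\alpha=0$, with $k=\min(m,\lfloor\tau/p\rfloor)$, the sum in (3) equals
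$$\frac{G}{\sigma_m}\,M\Big(\frac{\psi_1}G,\dots,\frac{\psi_k}G,0,\dots,0\Big).$$
Its absolute value is at most $G/\sigma_m$.

At the $e$th replacement, choose $m$ so that $\max|\varphi/f_A|\cdot G/\sigma_m\le\delta2^{-e-1}$. At $\alpha=0$, the absolute values of the densities (3) then add up to at most $\delta/2$. They involve finitely many bounded summands, so for small $\alpha$ they add up to at most $\delta$, uniformly in $\tau$. Thus $|\Pi_A-Q_\alpha|\le\delta Q_\alpha$. Since its output law is $f_A$, the measure $\Pi_A$ is a probability distribution.

*Consistency.* Add a dummy row $s_0$ and consider the $i$th summand. Patterns that are empty or have $t_1>i$ inherit (S) and (T) from $\lambda'$, because the law of the visible dummy entries depends only on $x_C$.

Suppose $t_1\le i$, and fix the view $v$ at the first abort. It involves only dummy rows and at most the first row of $\lambda'$. By (I), the vector $[1_v;w]$ lies in $af_A+\mathcal T_A$ for some scalar $a$. By (F1), the event $v$ has weight $a$ for every $x_H$. On this event the next state has measure $a\rho_B$, where $B=A\setminus\{j_1\}$, and this is consistent by induction. It remains to check (T) for the first abort. This requires that $af_B$ minus the marginal of $af_A+\mathcal T_A$ lie in $\mathcal T_B$, which follows from (F2). ∎

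**Lemma B.2.** *Assume (P1)–(P3) for the proper subsets of $A$. Let $Q$ be the law on states given by $Q_\alpha$ and an independent dummy row $s_0$. There is a $\delta_0\in(0,1)$ such that, if $\alpha\le\delta_0$, every consistent $P$ with $P[1;w]\in f_A+\mathcal T_A$ and $|P-Q|\le\delta_0Q$ has a perfect simulator.*

*Proof.* There are finitely many pairs $(C,x_C)$, so fix one and write $c^*=c_A^*$. We choose a small $\theta>0$ first and then $\delta_0\ll\theta$. Implied constants do not depend on $\alpha,\theta,\delta_0$ or the step. Use the density $dP/dQ$ to define $P$ jointly with $\tau$.

*The tables.* For a view $v=(v_1,\dots,v_t)$, let $\nu(v)=Q(\tau\ge t,\ \text{view }v)$. Let $k(v\mid u)$ be the probability of $v$ when the rows are generated as in $Q$ with $w_{A\cap C}=u$. Neither depends on $x_H$, and $k(v\mid u)\ge\nu(v)$. By (S) and (F1),
$$e(v):=P[1_v;w]-k(v\mid u)f_A\in\mathcal S_A.$$
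The entries of $e(v)$ with a given $u$ are at most $\delta_0k(v\mid u)$ in absolute value.

The map $\Gamma$ acts separately on each $u$. So it has a linear right inverse $\Lambda$, from $\mathcal S_A$ to the tables supported in $\operatorname{supp}c^*$, that does the same. Since $e(\emptyset)\in\mathcal T_A$, there is also a balanced table $c^\circ=O(\delta_0)$ of mass zero, supported in $\operatorname{supp}c^*$, with $\Gamma c^\circ=e(\emptyset)$. Define
$$c_v=k(v\mid u)\big(c^*+c^\circ-\Lambda e(\emptyset)\big)+\Lambda e(v)-(1-\theta)\nu(v)c^*.$$
Then $c_v\ge k(v\mid u)(\theta-O(\delta_0))c^*\ge0$. Moreover, $c_\emptyset=\theta c^*+c^\circ$ is balanced of mass $\theta$. With $\alpha_t=Q(\tau=t\mid\tau\ge t)$, linearity gives
$$\Gamma c_v=P[1_v;w]-(1-\theta)\nu(v)f_A,\tag{4}$$
$$\sum_{v'}c_{(v,v')}=c_v+\alpha_t(1-\theta)\nu(v)c^*.\tag{5}$$

*The simulator.* To *commit* with a strategy is to choose $x'_C$, query the trusted party, and choose $u$, as the strategy prescribes. A committed simulator holds the triple $(x'_C,w_C,u)$.

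At the start, the simulator commits with probability $\theta$, using $c_\emptyset/\theta$. Before producing $v_{t+1}$, it commits with probability $\alpha_t$, using $c^*$, unless it has already committed. If it is uncommitted, it shows the visible part of a dummy row. If it is committed, it shows $v'$ with probability proportional to the entry of $c_{(v,v')}$ at its triple.

By induction using (5), the simulator produces $v$ while uncommitted with probability $(1-\theta)\nu(v)$. On the event that it produces $v$ while committed, $(u,w_H)$ has measure $\Gamma c_v$. If no abort occurs, an uncommitted simulator eventually commits with $c^*$. So (4) shows that play without aborts is simulated perfectly.

*Aborts.* Suppose $j$ is aborted at step $t$, with view $v=(v_1,\dots,v_{t+1})$. Put $B=A\setminus\{j\}$ and $\nu=\nu(v)$. By (P1), $\nu>0$ for every view that can occur. Let $P'$ be the measure of the next state on this event. For a vector $y\in\mathbb R^{X_H\times W_A}$, let $F(y)$ put weight $y(x_H,w)$ on the frozen state $([w_T])_{H\subseteq T\subseteq B}$.

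A committed simulator shows the frozen rows determined by $u$ from now on. This accounts exactly for $F(\Gamma c_v)$. An uncommitted simulator must account for the remainder, so it must simulate
$$P''=\frac{P'-F(\Gamma c_v)}{(1-\theta)\nu}.$$
We check that (P3) for $B$ applies to $P''$.

First, $P'$ is consistent because $P$ is. The family $F(\Gamma c_v)$ is consistent by (F1) and (F2), since $\Gamma c_v\in\mathcal S_A$. So $P''$ is consistent.

Second, (4) and (T) show that $P''[1;w]$ differs from the marginal of $f_A$ by an element of $\mathcal T_B$. By (F2), it lies in $f_B+\mathcal T_B$.

Third, we compare $P''$ with $\rho_B$. When $\tau<t$, the next state is frozen at $w$, so this part of $P'$ cancels against the corresponding part of $F(\Gamma c_v)$. Therefore
$$P'-F(\Gamma c_v)=P'_{\tau\ge t}-F\big(P[1_v1_{\tau\ge t};w]-(1-\theta)\nu f_A\big).\tag{6}$$
Under $Q$, the event $\{v,\ \tau>t\}$ has probability $\nu$, and on it $w\sim f_A$. The event $\{v,\ \tau=t\}$ has probability $O(\alpha\nu)$, because frozen rows have dummy probability bounded below by (P1). On both events, the next state has law $\rho_B$.

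Hence the first measure on the right of (6) is $(1+O(\delta_0))\nu\rho_B$ pointwise. The second has total variation $O((\theta+\delta_0)\nu)$. It is carried by valid frozen states, whose $\rho_B$-probabilities are bounded below. It follows that
$$|P''-\rho_B|\le O(\theta+\delta_0)\,\rho_B\le\eta_B\,\rho_B$$
for small $\theta$. The uncommitted simulator runs the perfect simulator for $P''$, and the two branches together reproduce $P'$ exactly. ∎

## C Proof of Proposition 3.3

*Proof.* By Proposition 3.1, it suffices to show that (1) is equivalent to solvability of the linear system. Fix $x_3$ and write $f^i=f_{\{i,3\}}$. Let $a_t$ and $b_t$ be the outputs of the scripts $s_t[\{1,3\}]$ and $s_t[\{2,3\}]$.

*Necessity.* Given a solution $\lambda$ and locks $u_1,u_2$, put
$$\langle a,b\rangle=\sum_{x_1,x_2}\int u_1(x_1,a)\,u_2(x_2,b)\,d\lambda_x.$$
For $k\le t+1$, condition (T) for $C=\{1,3\}$ gives $\langle a_k,b_t\rangle=\langle a_k,w\rangle$. For $C=\{2,3\}$, it gives $\langle a_t,b_k\rangle=\langle w,b_k\rangle$. As in Example 2, $\langle a_t,w\rangle$ is therefore independent of $t$. At $t=1$ it vanishes, by (I) and (F2). At $t=L+1$ it is the left side of (1).

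*Sufficiency.* Let $E_i\supseteq\mathcal T^i$ be the space of vectors in $\mathbb R^{X_i\times W}$ that are supported on valid outputs and sum to zero for each $x_i$. Define $K\in E_1\otimes E_2$ by
$$K_{x_1,x_2}=\sum_wf(w\mid x)\,(\delta_w-f^1)\otimes(\delta_w-f^2).$$
Any $u_i\perp\mathcal T^i$ becomes a lock when it is centered under $f^i$ for each $x_i$. So (1) says that $u_1\otimes u_2$ annihilates $K$ whenever $u_1\perp\mathcal T^1$ and $u_2\perp\mathcal T^2$. Hence $K=\Delta+\Delta'$, with $\Delta\in\mathcal T^1\otimes E_2$ and $\Delta'\in E_1\otimes\mathcal T^2$.

Both marginals of $\Delta_{x_1,x_2}$ vanish. Also, $f-f^2\in\mathcal T^2$ for each $x_1$, by (F2). For fixed $(x_2,b)$ and fixed $(x_1,a)$, respectively, we obtain
$$\Delta(\cdot,b)\in\mathcal T^1,\qquad\Delta(a,\cdot)+f(a\mid x)(f^2-\delta_a)\in\mathcal T^2.\tag{7}$$

We build $\lambda=\lambda^0+\lambda^1$ from scripts whose entries are all frozen scripts. Take independent $w\sim f$, $\tilde a\sim f^1$ and $\tilde b\sim f^2$. In $\lambda^1$, take also an independent pair $(a',b')$ with signed weights $\Delta$. The pairs $(a_t,b_t)$ are as follows.

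| | $t=1$ | $t=2$ | $t=3$ | $t=4$ |
|---|---|---|---|---|
| $\lambda^0$ | $(\tilde a,\tilde b)$ | $(w,\tilde b)$ | $(w,w)$ | $(w,w)$ |
| $\lambda^1$ | $(\tilde a,b')$ | $(a',b')$ | $(a',\tilde b)$ | $(\tilde a,\tilde b)$ |

In these four rows, the entry for $\{3\}$ is one independent sample from $f_{\{3\}}$. Later rows are frozen, and entries for sets not containing party 3 are trivial.

The measure $\lambda^1$ contributes only to expressions that involve both $a'$ and $b'$, and no coalition sees both. So the output law, condition (I), and condition (S) for the empty pattern involve only $\lambda^0$. They hold because $v_1$ is independent of $w$ and the view can be generated from $(x_C,w_C)$.

For (T), there are four cases.

- If party 3 is aborted, the outcome is trivial and the expression vanishes.
- If $3\notin C$, the view is constant. Each outcome then has law $f_B$ for some live $B\supseteq A_\pi$, so (F2) applies.
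- Suppose $C=\{1,3\}$ aborts party 1 at step $t$. For $t\le2$, the expression is a linear combination of the second vectors in (7). For $t\ge3$, it vanishes.
- Suppose $C=\{2,3\}$ aborts party 2 at step $t$. For $t=1$, the expression is a multiple of $f^1-f\in\mathcal T^1$. For $t=2,3$, it is a linear combination of the first vectors in (7). For $t\ge4$, it vanishes.

Finally, every script run after an abort is frozen. So $V_\pi$ is a function of $V_\pi^-$ and the coalition's part of $o_\pi$. Condition (S) for $\pi$ then follows from (S) for $\pi^-$ and (T) for $\pi$, using (F1) and (F2). By induction on the number of aborts, $\lambda$ is admissible. ∎
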